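\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mO}{\mathcal{O}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\Num}{\operatorname{Num}}

\title[Moduli of surfaces with $p_g=0$, $K^2=8$]{Surfaces of general type with $p_g=0$, $K^2=8$ have at most five moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $h^1(S,T_S)\leq 5$ for every fake quadric $S$, that is, for every minimal surface of general type with $p_g=0$ and $K^2=8$. The bound is attained by a family of surfaces isogenous to a product, so the moduli space of fake quadrics has dimension exactly $5$. No assumption is made on the universal cover, on the automorphisms or on the bicanonical map. If the fundamental group is finite we obtain $h^1(S,T_S)\leq 4$, and even $h^1(S,T_S)\leq 3$ unless $S$ contains a curve of canonical degree at most $2$. The main tool is a construction which, on a surface of signature zero, turns a quadratic relation among Kodaira--Spencer classes into an orthogonal bundle with vanishing Chern classes.
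\end{abstract}

\maketitle

\section{Introduction}

The double planes with $\chi(\mO_S)=1$ and $K_S^2=8$ classified by Pardini in [Par03] (for $p_g=0$) and by Polizzi in [Pol03] (for $p_g=1$ and bicanonical map of degree $2$) are all isogenous to a product of curves. In both papers the largest family has dimension $5$. The starting point of both classifications is an involution, and [Pol03] ends by asking what else the moduli space contains, in particular whether there are surfaces which are not isogenous to a product. Here we show that, in the regular case, no other component can be larger than the known ones.

A minimal surface of general type with $p_g=q=0$ and $K_S^2=8$ has the Betti numbers of a smooth quadric and is called a \emph{fake quadric}. The classical examples are quotients of the bidisk. Those which are isogenous to a product were listed by Bauer, Catanese and Grunewald [BCG08]. Fake quadrics in general are not classified, and a well-known question of Hirzebruch asks whether one of them can be simply connected. The usual tools for estimating the number of moduli are missing, since there is neither a canonical map nor an Albanese map.

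For an arbitrary minimal surface of general type, Catanese [Ca84] bounded the number of moduli by $10\chi+3K^2+108$, which equals $142$ in our case. The refinements of Guerra and Pirola [GP06] and of Sun [Su12] keep the term $10\chi$. Reider [Re05] proved that $h^1(S,T_S)\leq 9(3c_2-K^2)$ when $K_S$ is ample and $K^2\geq\frac83c_2$, and in [Re21] he studied $H^1(S,T_S)$ for surfaces of positive signature. Fake quadrics have signature zero and lie just outside this range. Our result is the following.

\begin{theorem}\label{main}
Let $S$ be a minimal surface of general type with $p_g=0$ and $K_S^2=8$.
\begin{itemize}
\item[$(a)$] We have $h^1(S,T_S)\leq 5$. The moduli space of such surfaces has dimension exactly $5$.
\item[$(b)$] If $\pi_1(S)$ is finite, then $h^1(S,T_S)\leq 4$. If in addition $S$ contains no curve $C$ with $K_SC\leq2$, then $h^1(S,T_S)\leq 3$.
\end{itemize}
\end{theorem}

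We do not classify the surfaces which attain the bound in $(a)$, and we do not know whether $(b)$ is sharp.

The proof is based on the Yukawa product
\[
\operatorname{Sym}^2H^1(S,T_S)\longrightarrow H^2(S,-K_S)=H^0(S,2K_S)^\vee ,
\]
whose target has dimension $9$. A relation $\xi_1^2+\dots+\xi_r^2=0$ is exactly what is needed to assemble $T_S$, $\mO_S^r$ and $\Omega^1_S$ into an orthogonal bundle $\mV$. Because the signature is zero, $\mV$ has vanishing Chern classes. If $\mV$ is unstable we find a special subsheaf of $\Omega^1_S$, and we start again with that subsheaf. If $\mV$ is semistable it is an extension of unitary flat bundles, which forces $\pi_1(S)$ to be infinite. With six deformations there are so many relations that Hodge symmetry on $\mV$ produces a nef line bundle inside $\Omega^1_S$, and then $h^1(S,T_S)$ can be estimated directly.

The idea of reading Kodaira--Spencer classes as extensions and applying Bogomolov's inequality to them is due to Reider [Re05]. The Higgs bundle in Lemma \ref{higgs} is modelled on the one used by Simpson [Si88] to prove the Miyaoka--Yau inequality. Lemma \ref{hodge} is a twisted form of the first step in the theorem of Castelnuovo and de Franchis.

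The paper is organized as follows. Section \ref{tools} collects the facts on stable bundles that we need and describes the curves of low degree on a fake quadric. Section \ref{line} treats the case in which $\Omega^1_S$ contains a line bundle lying in the closed positive cone. In Section \ref{orth} we construct the orthogonal bundles and prove their semistability. Parts $(b)$ and $(a)$ of Theorem \ref{main} are proved in Sections \ref{finite} and \ref{moduli} respectively. Section \ref{open} lists some questions.

\medskip
\noindent\textbf{Notations and conventions.} We work over $\mathbb C$. Unless otherwise stated $S$ is a fake quadric, so that $q(S)=0$ and $c_2(S)=4$. We write $K$, $T$, $\Omega$, $\mO$ for $K_S$, $T_S$, $\Omega^1_S$, $\mO_S$. Line bundles are written additively, and $\equiv$ denotes numerical equivalence. For a coherent sheaf $\mF$ we put
\[
\deg\mF=c_1(\mF)K,\qquad \tau(\mF)=2\operatorname{ch}_2(\mF)=c_1(\mF)^2-2c_2(\mF).
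\]
The number $\tau$ is additive in exact sequences and has the parity of $c_1^2$. If $\mF$ is torsion-free then $\tau(\mF)\leq\tau(\mF^{\vee\vee})=\tau(\mF^\vee)$. Note that $\tau(\Omega)=0$. Stability always means slope stability with respect to $K$, which is ample by Lemma \ref{curves}.

\section{Some technical tools}\label{tools}

\subsection{Curves on a fake quadric}
The lattice $\Num(S)$ is unimodular of rank $2$, and $K$ is a characteristic vector of square $8$. We can therefore choose coordinates $(a,b)$ on $\Num(S)\otimes\mathbb Q$ in which
\[
(a,b)\cdot(a',b')=ab'+a'b,\qquad K\equiv(2,2),
\]
and in which $\Num(S)$ is either $\mathbb Z^2$ (the \emph{even} case) or $\{(a,b) : b\in\mathbb Z,\ a-b/2\in\mathbb Z\}$ (the \emph{odd} case). A line bundle of class $(a,b)$ has degree $2(a+b)$ and Euler characteristic $(a-1)(b-1)$. In the odd case we put $e=(-\frac12,1)$, so that $\deg e=1$ and $e^2=-1$. The only classes of square $-1$ or $-2$ are $\pm e$ and $\pm(1,-1)$. Hence
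\begin{equation}\label{neg}
L^2<0\ \text{ and }\ \deg L\geq2\quad\Longrightarrow\quad L^2\leq-3 .
\end{equation}

\begin{lemma}\label{curves}
\begin{enumerate}
\item $K$ is ample. Every integral curve has $p_a\geq1$, and its class $(a,b)$ satisfies $a\geq-\frac12$ and $b\geq0$.
\item A class $(a,b)$ with $a,b>0$ is nef and big if $S$ is even, or if $2a\geq b$.
\item An effective divisor of class $e$, $(1,0)$ or $(0,1)$ is integral and has $h^0=1$.
\item An effective divisor of class $(1,1)$ or $(\frac12,1)$ is reduced and connected. If it is reducible, it has two components, of classes $(1,0),(0,1)$ in the first case and $(1,0),e$ in the second. A divisor of class $(\frac12,1)$ has $h^0\leq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Miyaoka's inequality [Mi84], a smooth rational curve of square $-n$ satisfies $(n+1)^2/n\leq3c_2-K^2=4$. This fails for $n\geq2$, so there are no smooth rational curves and $K$ is ample. An integral curve thus has $p_a=(a+1)(b+1)\geq1$ and $a+b>0$, whence $a,b>-1$. This proves (1). Statement (2) follows, because a curve with $a=-\frac12$ has $b\geq1$.

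The assertions on components in (3) and (4) follow from (1). A moving curve of class $(1,0)$ or $(0,1)$ would give a genus $2$ fibration. By Xiao [Xi85], on a minimal surface of general type with $p_g=0$ this is possible only if $K^2\leq2$. Hence (3) holds. It also follows that a linear system of class $(\frac12,1)$ and positive dimension has irreducible general member. Its self-intersection is $1$, so if it had dimension at least $2$ then $S$ would be rational.
\end{proof}

\subsection{Bogomolov's inequality and flat bundles}
We use the following standard results.

\smallskip
\noindent(F1) (Bogomolov, Donaldson; see [Ko87], [Si92].) A semistable torsion-free sheaf $\mF$ of rank $r$ satisfies $\tau(\mF)\leq c_1(\mF)^2/r$. If equality holds, its Jordan--H\"older factors are locally free and projectively Hermitian flat, and for each of them $c_1/\mathrm{rank}\equiv c_1(\mF)/r$. Such a factor becomes nef after a formal twist by $-c_1(\mF)/r$.

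\smallskip
\noindent(F2) (Simpson [Si88], [Si92].) The same inequality holds for a stable Higgs bundle $(\mathcal H,\theta)$, and in case of equality its Hermitian--Einstein connection is projectively flat. If moreover $\mathcal H$ is a system of Hodge bundles, then $\operatorname{End}\mathcal H$ is the graded Higgs bundle of a polarized complex variation of Hodge structure. This variation is not unitary if $\theta\neq0$.

\smallskip
\noindent(F3) If $\mF$ is a unitary flat bundle, conjugation of harmonic forms identifies $H^i(S,\mF)$ antilinearly with $H^0(S,\Omega_S^i\otimes\mF^\vee)$.

\smallskip
\noindent(F4) If $\mF$ is projectively Hermitian flat and $-c_1(\mF)$ is nef and big, then $H^1(S,\mF)=0$. Indeed, on a finite cover on which $\det\mF$ has a suitable root, this is the Kawamata--Viehweg theorem with coefficients in a unitary flat bundle.

\smallskip
A map $\phi\colon\mS\to\Omega$ will be called \emph{essential} if $\ker\phi$ has no subsheaf of positive degree.

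\begin{lemma}\label{higgs}
Let $\mS$ be a stable bundle of rank $r$ and positive degree, and let $\phi\colon\mS\to\Omega$ be essential. Then $\tau(\mS)\leq c_1(\mS)^2/(r+1)$.

If $\tau(\mS)=c_1(\mS)^2=0$, then $\pi_1(S)$ is infinite and $\phi$ has rank one. Moreover $L=(\operatorname{im}\phi)^{\vee\vee}$ satisfies $L^2\geq0$ and $\deg L>0$.
\end{lemma}

\begin{proof}
Let $\mathcal H=\mS\oplus\mO$, with Higgs field $\phi\colon\mS\to\mO\otimes\Omega$. Its stability can be tested on saturated graded Higgs subsheaves. Such a subsheaf is either contained in $\ker\phi$ or of the form $\mS'\oplus\mO$ with $\mS'\subset\mS$. If it is proper, it has smaller slope than $\mathcal H$ in both cases. So $\mathcal H$ is stable and (F2) gives the inequality.

Assume that $\tau(\mS)=c_1(\mS)^2=0$. By (F2) there is a non-unitary representation of $\pi_1(S)$, so this group is infinite. The component of the curvature equation along $\mO$ shows that the semipositive form $i\phi\wedge\phi^*$ is closed and represents a positive multiple of $c_1(\mS)$. Its square has integral zero, so $\phi$ has rank one. By (F1) the class $L-c_1(\mS)/r$ is nef. Since $c_1(\mS)$ is a nonzero class in the closed positive cone, so is $L$.
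\end{proof}

\section{Line bundles in the cotangent bundle}\label{line}

The proof of Theorem \ref{main} splits in two according to whether the following condition holds:
\begin{itemize}
\item[$(*)$] there is no invertible subsheaf $L\subset\Omega$ with $L^2\geq0$ and $\deg L\geq0$.
\end{itemize}
Since $K$ is ample, $S$ has a K\"ahler--Einstein metric and $\Omega$ is polystable. If $\Omega$ is not stable, then $\Omega=L_1\oplus L_2$ with $\deg L_i=4=L_1L_2$. Hence $L_i^2=0$ and $(*)$ fails. If $\Omega$ is stable, its invertible subsheaves have degree at most $3$.

\begin{proposition}\label{fails}
If $(*)$ fails, then $\pi_1(S)$ is infinite and $h^1(T)\leq5$.
\end{proposition}

\begin{proof}
Suppose first that $\Omega$ is not stable. Then $S$ is a quotient of the bidisk [Be00]. If the lattice is irreducible, $H^1(T)=0$ by [MS63]. Otherwise $S$ is isogenous to a product and its Kuranishi space is smooth. The families listed in [BCG08] have dimension at most $5$.

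Suppose now that $\Omega$ is stable. Let $L_0\subset\Omega$ violate $(*)$, and let $L=L_0+R$, with $R\geq0$, be its saturation. There is an exact sequence
\begin{equation}\label{fol}
0\longrightarrow L\longrightarrow\Omega\longrightarrow\mathcal I_Z(K-L)\longrightarrow0,\qquad \operatorname{length}Z=4-\deg L+L^2\geq0 .
\end{equation}
We have $0\leq\deg L\leq3$, and the second coordinate of $L$ is non-negative. Also $L^2\leq0$, by Lemma \ref{higgs} if $\deg L>0$ and by the index theorem otherwise. In view of \eqref{neg} and \eqref{fol}, the possibilities are
\[
L\equiv0;\qquad L\equiv(1,0)\text{ or }(0,1);\qquad L\equiv e .
\]
In each of them $K-L$ is nef and big, so $H^1(L-K)=0$. The dual of \eqref{fol} then gives
\[
h^1(T)\leq\operatorname{length}Z+h^1(-L).
\]

\noindent\emph{Case 1: $L\equiv0$.} The bundle $L$ is torsion, so a finite \'etale cover of $S$ is irregular and $\pi_1(S)$ is infinite. By (F3) and \eqref{fol},
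\[
h^1(-L)=h^0(\Omega\otimes L)\leq h^0(2L)+h^0(K)\leq1 .
\]
Hence $h^1(T)\leq4+1$.

\smallskip
\noindent\emph{Case 2: $L\equiv(1,0)$ or $(0,1)$.} By Lemma \ref{higgs}, $\pi_1(S)$ is infinite. The trace-free part of $\operatorname{End}(L\oplus\mO)$ gives a self-conjugate polarized variation of weight $2$ with Hodge bundles $L$, $\mO$, $-L$. By Deligne's theorem [Zu79, \S2], its first cohomology group has a Hodge structure of weight $3$ computed by the filtered de Rham complex. In this structure $H^{0,3}=H^1(-L)$ and $H^{3,0}\subset H^0(\Omega\otimes L)$. Therefore
\[
h^1(-L)\leq h^0(\Omega\otimes L)\leq h^0(2L).
\]
A member of $|2L|$ has square zero and at most two components counted with multiplicity, both proportional to $L$. So $h^0(2L)\leq3$ and $h^1(T)\leq2+3$.

\smallskip
\noindent\emph{Case 3: $L\equiv e$.} A class of degree $1$ has negative square, so $L_0\equiv0$ and $R$ is an integral curve of class $e$. As in Case 1, $\pi_1(S)$ is infinite. Moreover
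\[
h^1(-L)\leq h^0(R,-L_0|_R)+h^0(\Omega\otimes L_0)\leq1+h^0(L+L_0)+h^0(K-R)\leq2 .
\]
Hence $h^1(T)\leq2+2$.
\end{proof}

\begin{lemma}\label{half}
If $(*)$ holds, a line bundle $\Gamma$ of class $(1,1)$ has $h^0(\Gamma)\leq1$.
\end{lemma}

\begin{proof}
Write $2\Gamma=K+N$ with $N$ torsion. If $h^0(\Gamma)\geq2$ then $h^0(K+N)\geq3$. By Riemann--Roch, Serre duality and (F3) we get $h^0(\Omega\otimes N)=h^1(K+N)>0$, contrary to $(*)$.
\end{proof}

\section{The orthogonal bundles}\label{orth}

In this section we assume $(*)$. Thus $\Omega$ is stable, and an invertible subsheaf of $\Omega$ of positive degree has negative square and degree at most $3$.

\subsection{Admissible subsheaves}

\begin{lemma}\label{table}
Let $\mS$ be a stable bundle of rank $r\geq2$ with $1\leq\deg\mS\leq7$ and $\tau(\mS)\geq0$. Let $\phi\colon\mS\to\Omega$ be essential. Then $\phi$ has rank $2$. If $D=K-\det\mS$ is effective, then, up to exchanging the coordinates in the even case, one of the following occurs:
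\[
\begin{array}{c|c|c|c|c}
\text{type}& D&\det\mS&\tau(\mS)&h^2(-\det\mS)\\ \hline
\mathrm{I}&(1,0)&(1,2)&0&6\\
\mathrm{II}&(1,1)&(1,1)&0&4\\
\mathrm{III}&(\frac12,1)&(\frac32,1)&1&5\\[2pt]
\mathrm{IV}&e&(\frac52,1)&1&7
\end{array}
\]
Type $\mathrm{III}$ requires $r=2$. In all cases $\det\mS$ is nef and big.
\end{lemma}

\begin{proof}
Lemma \ref{higgs} and $(*)$ give $c_1(\mS)^2>0$ and $0\leq\tau(\mS)\leq c_1(\mS)^2/(r+1)$. The classes of positive square and degree between $1$ and $7$ are
\[
(1,1),\ (1,2),\ (2,1),\ (\tfrac12,1),\ (\tfrac32,1),\ (\tfrac52,1),\ (\tfrac12,3).
\]
The parity of $\tau$ rules out $(\frac12,1)$ and determines $\tau$ in the other cases. So $\deg\mS\geq4$. The image of $\phi$ then has degree at least $4$, hence rank $2$. The class $K-(\frac12,3)$ is not effective. The last column follows from Lemma \ref{curves}, vanishing and Riemann--Roch.
\end{proof}

\begin{lemma}\label{extract}
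Let $\mS\neq0$ be a bundle whose Harder--Narasimhan slopes are all positive, with $\deg\mS\leq7$ and $\tau(\mS)\geq0$. Assume that $\mS$ has an essential map to $\Omega$. Then $\mS$ contains a stable locally free subsheaf of rank at least $2$ with positive degree and $\tau\geq0$.
\end{lemma}

\begin{proof}
Refine the Harder--Narasimhan filtration to one with stable torsion-free factors $\mF_1,\mF_2,\dots$, where $\mF_1\subset\mS$. Let $d_i$ and $r_i$ be their degrees and ranks. The sheaf $\mF_1$ is saturated, hence locally free. By (F1) and the index theorem,
\[
\sum_{i\geq2}\tau(\mF_i)\leq\sum_{i\geq2}\frac{d_i^2}{8r_i}\leq\frac{d_1(7-d_1)}{8r_1}.
\]
Suppose that $r_1=1$, so that $\mF_1$ embeds in $\Omega$. If $d_1=1$, then $\tau(\mS)\leq-1+\frac68$. If $d_1\geq2$, then $\tau(\mS)\leq-3+\frac{12}8$ by \eqref{neg}. Both are impossible, so $r_1\geq2$. The displayed sum is then an integer smaller than $1$, and therefore $\tau(\mF_1)\geq\tau(\mS)\geq0$.
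\end{proof}

\begin{definition}
A locally free subsheaf $\mG\subset\Omega$ of rank $2$ is \emph{admissible} if $\deg\mG>0$ and $\tau(\mG)\geq0$. It is \emph{minimal} if it contains no other admissible subsheaf.
\end{definition}

The sheaf $\Omega$ is admissible, and the degree drops along a proper inclusion. So minimal admissible subsheaves exist.

\begin{proposition}\label{adm}
An admissible subsheaf $\mG$ is stable. If $\mG\neq\Omega$, it is of one of the types $\mathrm{I}$--$\mathrm{IV}$, and
\[
h^1(T)\leq h^1(\mG^\vee)+\nu,
\]
where $\nu\in\{1,2\}$ is the number of components of the degeneracy divisor $D$ of $\mG\to\Omega$.
\end{proposition}

\begin{proof}
If $\mG$ is not stable, it is an extension of $L'\otimes\mathcal I$ by $L$, where $L,L'$ are line bundles with $\deg L\geq\deg L'>-\deg L$ and $\mathcal I$ is an ideal of finite colength. Then $\tau(\mG)\leq L^2+(\deg L)^2/8$. Since $1\leq\deg L\leq3$, this is negative by $(*)$ and \eqref{neg}. So $\mG$ is stable, and Lemma \ref{table} applies when $\mG\neq\Omega$.

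Put $Q=\mG^\vee/T$. It suffices to show that $h^0(Q)\leq\nu$. The curve $D$ is reduced and connected, and $Q$ is a pure sheaf on $D$ of rank one on each component. By Riemann--Roch,
\begin{equation}\label{rr}
\chi(Q)-\chi(\mO_D)=\tfrac12\bigl(\tau(\mG)+D^2\bigr),
\end{equation}
and this equals $0,1,1,0$ for the four types. If $D$ is integral, then $Q$ is torsion-free of rank one and degree at most $1$ on a curve with $p_a\geq1$. Hence $h^0(Q)\leq1$.

Let $D$ be reducible. If some section of $Q$ is generically nonzero on both components, it embeds $\mO_D$ in $Q$ with colength $1$, so $h^0(Q)\leq2$. Otherwise all sections are supported on one component $C$, and we may assume that they generate a nonzero subsheaf $Q'$. Let $\mG'$ be the dual of the preimage of $Q'$ in $\mG^\vee$. The computation \eqref{rr} gives $\tau(\mG')\geq-C^2\geq0$. So $\mG'$ is admissible with degeneracy divisor $C$, and $h^0(Q)=h^0(Q')\leq1$ by the integral case.
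\end{proof}

\subsection{The construction}
Let $\mG$ be an admissible subsheaf, and put $\mT=\mG^\vee$ and $M=\det\mG$. The cup product followed by $\mT\otimes\mT\to\Lambda^2\mT$ is a symmetric bilinear map
\[
H^1(\mT)\times H^1(\mT)\longrightarrow H^2(-M),\qquad(\xi,\eta)\longmapsto\xi\eta .
\]
We call it the \emph{Yukawa product} of $\mG$.

\begin{definition}
An \emph{orthogonal extension} of $\mG$ is a bundle $\mV$ with a non-degenerate $\mO$-valued quadratic form and an isotropic subbundle $\mT\subset\mV$, such that $\mT^\perp/\mT\cong\mO^r$ with $r\geq1$. We also require that the extension
\[
0\longrightarrow\mT\longrightarrow\mT^\perp\longrightarrow\mO^r\longrightarrow0
\]
be given by $r$ linearly independent classes in $H^1(\mT)$.
\end{definition}

For such a bundle we have $\mV/\mT^\perp=\mG$, and so
\[
c_1(\mV)=0,\qquad\tau(\mV)=2\tau(\mG).
\]
The composite $\mV\to\mG\subset\Omega$ is essential, because $\mT$ is stable of negative degree.

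\begin{lemma}\label{construct}
If $\operatorname{Sym}^2H^1(\mT)\to H^2(-M)$ is not injective, then $\mG$ has an orthogonal extension.
\end{lemma}

\begin{proof}
Diagonalizing a nonzero element of the kernel, we find independent classes $\xi_1,\dots,\xi_r$ with $\sum\xi_i^2=0$. Give $\mT\oplus\mO^r\oplus\mG$ the orthogonal sum of the duality pairing and the standard form. Let $\mathcal U$ be the sheaf of its isometries which preserve the flag $\mT\subset\mT\oplus\mO^r$ and induce the identity on the graded pieces. There is a central extension
\[
1\longrightarrow\Lambda^2\mT\longrightarrow\mathcal U\longrightarrow\mT^{\oplus r}\longrightarrow1 .
\]
In exponential coordinates its group law is $(u,c)(u',c')=(u+u',\,c+c'+\frac12\sum u_i\wedge u'_i)$. Hence the coboundary of $(\xi_1,\dots,\xi_r)$ in $H^2(\Lambda^2\mT)$ is $\frac12\sum\xi_i^2=0$. So this class lifts to a $\mathcal U$-torsor, and twisting $\mT\oplus\mO^r\oplus\mG$ by the torsor gives $\mV$.
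\end{proof}

\subsection{Semistability}
Let $\mV$ be an orthogonal extension of $\mG$. Let $\mS\subset\mV$ be an isotropic subsheaf whose image in $\mG$ has rank $2$, and let $\mG'\subset\mG$ be the double dual of this image. Isotropy gives $\mS\cap\mT=0$. So $\mS_0=\mS\cap\mT^\perp$ embeds in $\mO^r$ as an isotropic subsheaf, of rank $s\leq r/2$. We can write
\[
\det\mS_0=-D_1,\qquad\det\mG'=M-D_2,\qquad\det\mS=M-D_1-D_2,
\]
where $D_1\geq0$ is the divisor of a nonzero Pl\"ucker coordinate of $\mS_0$ and $D_2\geq0$ is the degeneracy divisor of $\mG'\to\mG$.

\begin{lemma}\label{constant}
If $h^0(D_1)=1$, then $\mS_0\subset I\otimes\mO$ for a subspace $I\subset\mathbb C^r$ of dimension $s$, and $D_2\neq0$. In all cases $\deg\mS<\deg\mG$.
\end{lemma}

\begin{proof}
If $h^0(D_1)=1$, the Pl\"ucker coordinates of $\mS_0$ are proportional, which gives $I$. The bundle $\mV/\mT$ is dual to $\mT^\perp$. Its quotient by $I\otimes\mO$ is therefore an extension of $\mG$ by $\mO^{r-s}$ given by $r-s\geq1$ independent classes, so it does not split. The subsheaf $\mS/\mS_0$ splits it over $\mG'$. Hence $\mG'\neq\mG$, that is, $D_2\neq0$. In particular $D_1$ and $D_2$ are never both zero.
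\end{proof}

\begin{proposition}\label{semistable}
If $\mG$ is minimal, then every orthogonal extension $\mV$ of $\mG$ is semistable.
\end{proposition}

\begin{proof}
Suppose not. Let $\mS\neq0$ be the step of the Harder--Narasimhan filtration of $\mV$ made of the factors of positive slope. There is no nonzero map $\mS\to\mS^\vee$, so $\mS$ is isotropic. Since the filtration is self-dual, $\mS^\perp/\mS$ is zero or semistable with $c_1=0$, and $\mV/\mS^\perp$ has finite colength in $\mS^\vee$. By (F1),
\[
0\leq\tau(\mV)\leq2\tau(\mS).
\]
If the image of $\mS$ in $\mG$ has rank one then $\deg\mS\leq3$. If it has rank two then $\deg\mS\leq7$ by Lemma \ref{constant}. By Lemma \ref{extract} we may replace $\mS$ by a stable subsheaf of rank at least $2$, still isotropic, with $\deg\mS>0$ and $\tau(\mS)\geq0$. The same estimates show that it has degree at most $7$.

By Lemma \ref{table} the image of $\mS$ in $\mG$ has rank $2$, and we use the notation introduced above. Let $D$ be the degeneracy divisor of $\mG\to\Omega$. The divisor
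\[
K-\det\mS=D+D_1+D_2
\]
is effective, so it appears in the table of Lemma \ref{table}.

We claim that $D_2\neq0$ and $\tau(\mS_0)\leq0$. This is clear from Lemma \ref{constant} if $s=0$. If $s\geq1$, then $\mS$ has rank at least $3$ and is of type I, II or IV. Lemmas \ref{curves} and \ref{half} give $h^0(D_1)=1$, so $D_2\neq0$ and $\mS_0\subset I\otimes\mO$. Being a proper part of $D+D_1+D_2$, the divisor $D_1$ is zero or an integral curve of square zero. The sheaf $(I\otimes\mO)/\mS_0$ is globally generated and its support cycle is $D_1$. Its Euler characteristic is therefore at least $\chi(\mO_{D_1})$. By Riemann--Roch this means that $\tau(\mS_0)\leq D_1^2=0$, which proves the claim.

It follows that $\tau(\mG')\geq\tau(\mS)-\tau(\mS_0)\geq0$ and $\deg\mG'\geq\deg\mS>0$. So $\mG'$ is admissible and properly contained in $\mG$, a contradiction.
\end{proof}

\begin{corollary}\label{flat}
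Let $\mG$ be minimal, and assume that $\operatorname{Sym}^2H^1(\mT)\to H^2(-M)$ is not injective. Then $\tau(\mG)=0$ and $\pi_1(S)$ is infinite.
\end{corollary}

\begin{proof}
By Lemma \ref{construct} and Proposition \ref{semistable} there is a semistable bundle $\mV$ with $c_1=0$ and $\tau(\mV)=2\tau(\mG)\geq0$. By (F1) we have $\tau(\mG)=0$, and $\mV$ is a successive extension of unitary flat bundles. If the universal cover $\widetilde S$ were compact, then $H^1(\mO_{\widetilde S})=0$ and $\mV$ would become trivial on $\widetilde S$. The nonzero map $\mV\to\Omega$ would then give a nonzero holomorphic $1$-form on $\widetilde S$, which is impossible.
\end{proof}

\section{Fake quadrics with finite fundamental group}\label{finite}

\begin{proof}[Proof of Theorem \ref{main}$(b)$]
Condition $(*)$ holds by Proposition \ref{fails}. Let $\mG$ be a minimal admissible subsheaf and put $n=h^1(\mG^\vee)$. Corollary \ref{flat} gives
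\[
\tfrac12n(n+1)\leq h^2(-\det\mG).
\]
If $\mG=\Omega$, the right-hand side is $9$ and $h^1(T)\leq3$. For types I and IV we get $n\leq3$, and $D$ is an integral curve of degree at most $2$. For types II and III we get $n\leq2$, and if $D$ is reducible its components have degree at most $2$. Proposition \ref{adm} now gives both assertions.
\end{proof}

\begin{remark}
The construction is not limited to $\chi=1$. Let $S$ be a surface of general type with $K^2\geq8\chi$ and $\Num(S)=\mathbb ZK$. Lemmas \ref{construct} and \ref{constant} hold for $\mG=\Omega$ with the same proofs. A maximal destabilizing subsheaf of $\mV$ would be isotropic of degree at least $K^2$. Its image in the semistable bundle $\Omega$ would have rank $2$, contradicting Lemma \ref{constant}. So the proof of Corollary \ref{flat} applies. If $K^2>8\chi$, or if $\pi_1(S)$ is finite, the Yukawa product is injective and
\[
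h^1(T)<\sqrt{2(K^2+\chi)}.
\]
\end{remark}

\section{The moduli space}\label{moduli}

To prove that $h^1(T)\leq5$ we may assume $(*)$, by Proposition \ref{fails}. We suppose that $h^1(T)\geq6$ and look for a contradiction.

Fix a minimal admissible subsheaf $\mG$ and keep the notation $\mT$, $M$. By Proposition \ref{adm}, $h^1(\mT)$ is at least $5,4,4,5$ for types I, II, III, IV. In each case, and also when $\mG=\Omega$, the Yukawa product is not injective for dimension reasons. Corollary \ref{flat} gives $\tau(\mG)=0$, which excludes types III and IV. We put $p=h^2(-M)$ and choose a subspace $V\subset H^1(\mT)$ of dimension $n$, where
\begin{equation}\label{np}
(n,p)=(6,9)\ \text{ if }\mG=\Omega,\qquad(5,6)\ \text{ for type I},\qquad(4,4)\ \text{ for type II}.
\end{equation}

\subsection{Zero divisors of the Yukawa product}
Let $\xi,\eta\in V$ be independent classes with $\xi\eta=0$. The class $\xi$ defines an extension
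\[
0\longrightarrow\mO\longrightarrow\mA\longrightarrow\mG\longrightarrow0 .
\]
Since $\mG(-M)\cong\mT$, we obtain an exact sequence
\begin{equation}\label{ann}
H^1(\mA(-M))\longrightarrow H^1(\mT)\xrightarrow{\ \pm\xi\ }H^2(-M).
\end{equation}
So $\eta$ lifts to an extension
\[
0\longrightarrow\mA\longrightarrow\mW\longrightarrow M\longrightarrow0 .
\]
The bundle $\mW$ has rank $4$, with $\det\mW=2M$ and $\tau(\mW)=M^2=c_1(\mW)^2/4$.

The wedge product makes $\mV=(\Lambda^2\mW)(-M)$ an orthogonal bundle. It contains the isotropic subbundle $(\mO\wedge\mA)(-M)\cong\mT$. Its orthogonal $\mT^\perp$ is the sum of
\[
(\Lambda^2\mA)(-M)\cong\mA^\vee\qquad\text{and}\qquad(\mO\wedge\mW)(-M)\cong(\mW/\mO)(-M),
\]
which are the extensions of $\mO$ by $\mT$ with classes $\pm\xi$ and $\pm\eta$. Thus $\mV$ is an orthogonal extension of $\mG$ with $r=2$. By Proposition \ref{semistable} it is semistable, and hence so is $\mW$. By (F1), the Jordan--H\"older factors of $\mW$ are projectively Hermitian flat with $c_1/\mathrm{rank}\equiv M/2$.

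\begin{lemma}\label{one}
For every nonzero $\xi\in V$, the space $\{\eta\in V:\xi\eta=0\}$ has dimension at most $1$.
\end{lemma}

\begin{proof}
Otherwise it contains a class $\eta$ independent of $\xi$, and we can form $\mW$. Since $M$ is nef and big, (F4) gives $H^1(\mW(-M))=0$. Hence $h^1(\mA(-M))\leq h^0(\mO)=1$, which contradicts \eqref{ann}.
\end{proof}

Let
\[
Y=\{([\xi],[\eta])\in\mathbb P(V)\times\mathbb P(V):\xi\eta=0\}.
\]
This set is cut out by $p$ sections of $\mO(1,1)$. So it is non-empty, and its components have dimension at least $2n-2-p$. This number is $1,2,2$ in the three cases of \eqref{np}. By Lemma \ref{one}, both projections $Y\to\mathbb P(V)$ are injective. We call a point of $Y$ \emph{good} if $\xi$ and $\eta$ are independent and $\mW$ is stable.

\begin{lemma}\label{support}
Let $\Gamma\equiv M/2$ be an effective divisor. Then the kernel of $H^1(\mT)\to H^1(\mT(\Gamma))$ has dimension at most $1$.
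\end{lemma}

\begin{proof}
Either $\mG=\Omega$ and $\Gamma\equiv(1,1)$, or $\mG$ is of type I and $\Gamma\equiv(\frac12,1)$. In both cases $\Gamma$ is reduced, connected, nef and big. Each of its subcurves is connected and has square at most $2$. It suffices to show that $\mT(\Gamma)|_\Gamma$ does not have two independent sections $v_1,v_2$.

Suppose it does. The product $v_1\wedge v_2$ is a section of $(2\Gamma-M)|_\Gamma$. It extends to $S$ because $H^1(\Gamma-M)=0$. If it were nonzero, the numerically trivial bundle $2\Gamma-M$ would be trivial. Then $M$, and hence $K$, would be effective, contrary to $p_g=0$.

So $v_1$ and $v_2$ generate a pure sheaf $Q$ which has rank one on each component of a subcurve $\Gamma'\subset\Gamma$. A general combination of them embeds $\mO_{\Gamma'}$ in $Q$ with finite colength. The colength is positive, since $h^0(Q)\geq2$. Let $\mG'$ be the dual of the preimage of $Q$ in $\mT(\Gamma)$. Then $\mG'\subsetneq\mG$ and $\deg\mG'\geq\frac12\deg M>0$. As in \eqref{rr}, we have $\tau(\mG')\geq2-(\Gamma')^2\geq0$. This contradicts the minimality of $\mG$.
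\end{proof}

\begin{lemma}\label{good}
$Y$ contains good points. If $\mG=\Omega$, all but finitely many points of $Y$ are good.
\end{lemma}

\begin{proof}
The set $Y$ meets the diagonal in finitely many points. Otherwise we could differentiate $\xi(t)^2=0$ along a curve and obtain $\xi\xi=\xi\dot\xi=0$, against Lemma \ref{one}.

Consider a point off the diagonal for which $\mW$ is not stable. Then $\mW$ has a proper subbundle $\mF$ with $c_1/\mathrm{rank}\equiv M/2$.

If $\mF$ has rank $2$, then $N=(\Lambda^2\mF)(-M)$ is a numerically trivial line bundle in $\mV$. By $(*)$ it lies in $\mT^\perp$, and by stability it does not lie in $\mT$. So it maps non-trivially to $\mO^2$. Hence $N=\mO$ and $H^0(\mT^\perp)\neq0$, which contradicts the independence of $\xi$ and $\eta$.

If $\mF$ has rank $1$, then $\operatorname{Hom}(\mF,\mA)=0$ because $\mG$ is stable. So $\mF=M-\Gamma$ for an effective divisor $\Gamma\equiv M/2$, and $\eta$ maps to zero in $H^1(\mT(\Gamma))$. If $\mF$ has rank $3$, the same argument applied to $\mW^\vee\otimes M$ gives this conclusion for $\xi$.

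By Lemma \ref{support} and the injectivity of the projections, each $\Gamma$ accounts for at most two points of $Y$. Since $q=0$, the divisors $\Gamma$ fill finitely many linear systems. If $\mG=\Omega$, these have dimension $0$ by Lemma \ref{half}. For type I they have dimension at most $1$ by Lemma \ref{curves}. For type II there are none, since $M/2\notin\Num(S)$. Comparing with the dimension of $Y$ proves the lemma.
\end{proof}

\subsection{Hodge symmetry}

\begin{lemma}\label{hodge}
Let $([\xi],[\eta])$ be a good point. If $\zeta\in V$ and $\zeta^2\in\xi V+\eta V$, then $\zeta\in\langle\xi,\eta\rangle$.
\end{lemma}

\begin{proof}
The bundle $\mW$ is projectively Hermitian flat and $c_1(\mV)=0$, so $\mV$ is unitary flat. Since $H^0(\mG)=0$, we have $H^0(\mV/\mT)=\mathbb C^2$. Hence the kernel of $H^1(\mT)\to H^1(\mV)$ is exactly $\langle\xi,\eta\rangle$.

Suppose that $\zeta\notin\langle\xi,\eta\rangle$, and let $z\neq0$ be its image in $H^1(\mV)$. The class $z\wedge z\in H^2(\Lambda^2\mV)$ is the image of $\zeta^2$. It vanishes, because $\zeta^2\in\xi V+\eta V$ and both $\xi$ and $\eta$ map to zero.

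By (F3), $z$ is represented by $\bar\omega$ for a nonzero $\omega\in H^0(\Omega\otimes\mV^\vee)$. The form $\omega\wedge\omega\in H^0(K\otimes\Lambda^2\mV^\vee)$ is holomorphic, and its conjugate represents $z\wedge z=0$. So $\omega\wedge\omega=0$. This means that the map $\omega\colon\mV\to\Omega$ has rank one. Its image is a quotient of a nef bundle, so the double dual of the image is a nef line bundle contained in $\Omega$. This contradicts $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}$(a)$]
Take a good point and put $U=\xi V+\eta V$. By Lemma \ref{one} we have $\dim\xi V=\dim\eta V=n-1$. By Lemma \ref{hodge}, the homogeneous quadratic map
\[
V/\langle\xi,\eta\rangle\longrightarrow H^2(-M)/U,\qquad\zeta\longmapsto\zeta^2,
\]
has no non-trivial zero. So the dimension of its source is at most that of its target, and
\[
n-1\leq\dim U\leq p-n+2 .
\]
This is false for $(n,p)=(5,6)$ and for $(n,p)=(4,4)$. Hence $\mG=\Omega$ and $\dim U=5$. We conclude that
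\begin{equation}\label{equal}
\xi V=\eta V\quad\text{at every good point.}
\end{equation}

Keep the good point fixed and put $\ell=\langle\xi,\eta\rangle$. For every nonzero $x\in\ell$, multiplication by $x$ maps the $6$-dimensional space $V$ into the $5$-dimensional space $U$. By Lemma \ref{one}, $xV=U$ and the annihilator of $x$ is spanned by one vector $y$. For general $x$ the point $([x],[y])$ is good, by Lemma \ref{good}. So $yV=U$ by \eqref{equal}. In particular $y^2\in U$, and Lemma \ref{hodge} gives $y\in\ell$.

The relation $xy=0$ is not proportional to $\xi\eta=0$ in $\operatorname{Sym}^2\ell$. So the span $U_0$ of all products of two elements of $\ell$ has dimension at most $1$. By Lemma \ref{one} it has dimension exactly $1$. Moreover every nonzero $x\in\ell$ satisfies $x\ell=U_0$ and has its annihilator inside $\ell$. It follows that every nonzero $x\in\ell$ induces an injective map
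\[
V/\ell\longrightarrow U/U_0 .
\]
Both spaces have dimension $4$, and a pencil of square matrices over $\mathbb C$ always has a singular member. This contradiction proves that $h^1(T)\leq5$.

Since $K$ is ample, the moduli space is locally a finite quotient of the Kuranishi space of $S$. So it has dimension at most $5$. The surfaces $(C\times F)/\mathbb Z_2^3$ with $g(C)=5$ and $g(F)=3$ form a family of dimension $5$; see [Par03] and [BCG08]. The dimension is therefore exactly $5$.
\end{proof}

\section{Open problems}\label{open}

\noindent\textbf{Problem 1.} Is every fake quadric with $h^1(T)=5$ isogenous to a product? The same question can be asked when $h^1(T)=4$, the first value which forces a relation for the Yukawa product.

\medskip
\noindent\textbf{Problem 2.} Find the largest number of moduli of a fake quadric with finite fundamental group.

\medskip
\noindent\textbf{Problem 3.} Let $S$ be any minimal surface of general type with $K^2=8\chi$, and suppose that $\Omega^1_S$ has a semistable orthogonal extension. Is the universal cover of $S$ the bidisk?

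\end{document}
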